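# On Ordinary Lines, Triple Points, and Cubic Curves in the Plane

Claude

*Autonomous unpublished manuscript*

**Abstract**

We determine the structure of planar point sets with few ordinary lines (lines containing exactly two of the points), with no restriction on how few. We show: (i) A set of $n$ points in the real plane with at most $Kn$ ordinary lines, for any $K\ge1$, differs in $O(K)$ points from a collinear set, from a projective image of a regular polygon together with its directions, or from a coset of a finite subgroup of an irreducible cubic curve. Green and Tao proved this for $K$ up to a small power of $\log\log n$. In particular, $o(n^2)$ ordinary lines force all but $o(n)$ of the points onto a cubic. (ii) If $n$ lines in the plane have at least $n^2/6-Kn$ triple points, then their duals differ in $O(K)$ points from such a coset. (iii) If $n$ points, no three collinear, determine at most $n+K$ directions, then they differ in $O(K)$ points from an affinely regular polygon.

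## 1 Background

A *triple point* of a set of lines is a point incident to at least three of them. Extending the work of Guth and Katz [8] on joints, Elekes, Kaplan and Sharir [5] showed that $n$ lines in $\mathbb R^3$ have only $O(n^{3/2})$ triple points, provided that no plane contains more than $O(n)$ of these points. Planes have to be excluded, because $n$ coplanar lines can have about $n^2/6$ triple points. This paper concerns the excluded case: what do coplanar lines with so many triple points look like?

The question is usually posed in dual form. Elekes and Szabó [6] conjectured that if a large set of $n$ points spans $cn^2$ lines with three or more points, then at least ten of the points lie on a cubic curve. They proved this for points on an algebraic curve of bounded degree. When $c$ is close to its largest possible value $1/6$, few pairs of points are left to span *ordinary* lines, that is, lines with exactly two points. So this is a special case of the problem of describing the sets with few ordinary lines.

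Three kinds of sets in the real projective plane have only linearly many ordinary lines. We call them *standard*:

- (a) a set of collinear points;
- (b) a projective image of Böröczky's configuration, which consists of the vertices of a regular $m$-gon and the $m$ points at infinity on its sides and diagonals;
- (c) a coset $g+H$, with $3g\in H$, of a finite subgroup $H$ of the group of smooth real points of an irreducible cubic.

Green and Tao [7] proved that a set of $n$ points with at most $Kn$ ordinary lines differs from a standard set in $O(K)$ points, provided that $n\ge\exp\exp(CK^C)$. This was the key to their solution, for large $n$, of the Dirac–Motzkin conjecture and of the orchard problem. Some of their intermediate statements have polynomial bounds, but these too are empty when $K$ is comparable to $n$. We know of no earlier structure theorem that assumes only that a small constant fraction of the pairs span ordinary lines.

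In this paper we remove the restriction on $K$ altogether. We obtain the following results.

(i) For every $K\ge 1$, a set of $n$ points with at most $Kn$ ordinary lines differs from a standard set in $O(K)$ points, where the constant is absolute. This is best possible up to the constant.

(ii) The conjecture of Elekes and Szabó holds for all $c$ sufficiently close to $1/6$, in a strong form: all but $O((1/6-c)n+1)$ of the points lie on one cubic.

(iii) Jamison's theorem [9] on sets with few directions is stable under the addition of linearly many directions.

The conjecture of Elekes and Szabó for small $c$ is not settled here.

Our starting point is that of Green and Tao. By Melchior's identity, the dual arrangement looks locally like a triangular grid, and by Chasles's theorem each piece of grid comes from a cubic. When $K=\delta n$, however, these pieces have bounded size, and each of quadratically many pieces might come from a different cubic. The new part of the proof is the passage from bounded pieces to one curve. In Section 3 we show that, for most pieces, the number of points on the cubic keeps growing through all the levels of a hierarchical cutting. This adapts the use of cuttings for incidence bounds by Clarkson et al. [2]. The argument fails for cubics made of three concurrent lines. These are treated in Section 4.1, with stopping times and covering lemmas of the kind used in harmonic analysis.

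## 2 Tools from combinatorial geometry

We use the following standard facts.

**Rich lines.** By the Szemerédi–Trotter theorem [13], at most $O(n^2/k^3+n/k)$ lines contain $k\ge2$ or more of $n$ given points.

**Cuttings.** By a theorem of Chazelle [1], there is an absolute constant $r\ge2$ with the following property. For any $n$ lines in $\mathbb R^2$ there are subdivisions $\Xi_0=\{\mathbb R^2\},\Xi_1,\ldots$, defined while $r^i\le n$, each refining the preceding one. The subdivision $\Xi_i$ has $O(r^{2i})$ possibly unbounded triangular cells, and the interior of each meets at most $n/r^i$ of the lines.

**Covering.** A finite family of intervals on a line, or of arcs on a circle, has a subfamily with the same union that covers no point more than twice.

**Group laws** (see [7]). The smooth real points of an irreducible cubic form an abelian group, in which three distinct points are collinear exactly when their sum is zero. The same holds for a conic and a line, with two points on the conic and one on the line, and with each component parametrized by the group. If the line is at infinity, the group is $\mathbb R/\mathbb Z$, $\mathbb R$ or $\mathbb R^*$, according as the conic is an ellipse, a parabola or a hyperbola. For three lines, with one point on each, the group is $\mathbb R$ if the lines are concurrent and $\mathbb R^*$ otherwise, and the parameter on each line is a projective coordinate.

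The next proposition is a form of Corrádi's lemma.

**Proposition 1** *Let $N$ exceed a suitable absolute constant. Let $S_1,\ldots,S_h$ be subsets of a set of size at most $N$, each of size at least $N^{2/3}$, such that any two share at most nine elements. Then $\sum_i|S_i|\le2N$.*

**Proof.** Put $s=\sum_i|S_i|$. By the Cauchy–Schwarz inequality,
$$s^2/N\le\sum_{i,j}|S_i\cap S_j|\le s+9h^2\le s+9s^2N^{-4/3}.\qquad\square$$

For a vertex $v$ of an arrangement of $n$ lines, let $Z(v,k)$ be the number of lines that can be reached from $v$ by a segment whose relative interior is crossed by at most $k$ lines.

**Proposition 2** *For $k\ge2$ we have $\sum_vZ(v,k)=O(n^2k)$.*

**Proof.** We use the technique of Clarkson and Shor [3], and may assume $k\le n$. Fix a line $x$, and sample each other line with probability $1/k$. Let $v\notin x$ be a vertex from which $x$ can be so reached. With probability at least $1/(4k^2)$, it is a vertex of a face of the sample whose closure meets $x$. By the zone theorem [10], these faces have $O(n/k)$ vertices in expectation. Hence there are $O(nk)$ such vertices $v$. $\square$

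We also need two facts on sums. The first is a form of a classical rearrangement inequality.

**Proposition 3** *For finite sets $A,B,C\subset\mathbb R^*$, the equation $abc=1$ has at most $\frac14(|A||B|+|B||C|+|C||A|)+1$ solutions in $A\times B\times C$.*

**Proof.** There are four sign patterns, and each pair of sign classes occurs in one of them. Taking logarithms, it suffices to prove the bound, with $1/4$ in place of $1$, for $a+b+c=0$ in $\mathbb R$. Let the sizes be $\alpha\le\beta\le\gamma$, and put $d=\alpha+\beta-\gamma$. If $d\le0$, the trivial bound $\alpha\beta$ suffices.

Otherwise, note that deleting the largest element of $A$ and the smallest element of $B$ destroys at most one solution for each $c$. Doing this $s=\lfloor d/2\rfloor$ times bounds the number of solutions by
$$s\gamma+(\alpha-s)(\beta-s)\le\alpha\beta-\frac{d^2-1}4\le\frac{\alpha\beta+\beta\gamma+\gamma\alpha+1}4.\qquad\square$$

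**Proposition 4** ([7, Proposition A.5]) *There is an absolute constant $c>0$ for which the following holds. Let $A,B,C$ be subsets of an abelian group whose sizes are within $k$ of $m$, where $1\le k\le cm$. Suppose that $a+b\notin C$ for at most $km$ pairs $(a,b)\in A\times B$. Then, for some finite subgroup $H$ and some $x,y$, the sets $A,B,C$ differ in $O(k)$ elements from $x+H$, $y+H$, $x+y+H$, respectively.*

## 3 The Green–Tao grids: Review and extension

Let $P$ be a set of $n$ points, not all collinear, in the real projective plane, and let $L$ be the arrangement of the dual lines. We use the same letter for a point of $P$ and for its dual line. A vertex of $L$ of multiplicity $k$ corresponds to a line with exactly $k$ points of $P$. Let $t_k$ be the number of such vertices, and let $f_s$ be the number of faces with $s$ sides. Euler's formula gives Melchior's identity [11]
$$t_2=3+\sum_{k\ge4}(k-3)t_k+\sum_{s\ge4}(s-3)f_s.\tag{1}$$
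For a set $E$ of vertices, write $\|E\|$ for the sum of their multiplicities.

**Good vertices.** Call a vertex *regular* if it has multiplicity 3 and all its incident faces are triangles. Fix an integer $\rho\ge20$, and assume $n>20\rho$. Call a vertex *good* (or *$\rho$-good*) if every vertex within distance $3\rho$ of it, in the graph of the arrangement, is regular. Let $E_0$ be the set of vertices that are not good.

**Proposition 5** $\|E_0\|=O_\rho(t_2)$.

**Proof.** By (1), the multiplicities of the irregular vertices sum to $O(t_2)$. Every other vertex of $E_0$ is reached from an irregular one by a path of length at most $3\rho$ whose remaining vertices have degree 6. $\square$

Unfolding the triangles around a good vertex $v$ gives a piece of the triangular grid, which we call the *patch* of $v$. It consists of three sequences of lines $a_i,b_j,c_k$, for $|i|,|j|,|k|\le\rho$, which we call *runs*. The lines $a_0,b_0,c_0$ pass through $v$. Whenever $i+j+k=0$, the lines $a_i,b_j,c_k$ meet at a vertex of multiplicity 3. Each line meets the lines of another run, in order, at consecutive vertices.

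All these lines are distinct. Indeed, lines of different runs cross in the unfolded region. If, say, $a_i=a_{i'}$, then $b_0$ would have at most $2\rho$ vertices, all of multiplicity 3, contradicting $n>20\rho$.

**Proposition 6** *The points of a patch are smooth points of a unique cubic, and each run is an arithmetic progression in its group, with a common difference. The cubic is of one of four types:*

- *irreducible;*
- *a conic carrying two runs and a line carrying the third;*
- *three non-concurrent lines, each carrying one run (the multiplicative type);*
- *three concurrent lines, each carrying one run (the additive type).*

*A run on a line or on a conic consists of consecutive points of $P$ along that curve.*

**Proof.** The existence of the cubic is shown as in [7]. For $i+j+k=0$, the nine points with indices within 1 of $i,j,k$ form the intersection of two triples of lines. By Chasles's theorem, a cubic through eight of them contains the ninth. Choose a cubic $\gamma$ through $a_2$ and the nine points around $(0,0,0)$. The centers
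$$(1,0,-1),\ (1,-1,0),\ (0,1,-1),\ (0,-1,1),\ (-1,1,0)$$
add $c_{-2},b_{-2},b_2,c_2,a_{-2}$, in this order. If all indices up to $s\ge2$ in absolute value are covered, then the center $(s,-1,1-s)$ adds $a_{s+1}$, and the other five new points are added symmetrically.

A line through a triple $a_i,b_j,c_k$ that is not contained in $\gamma$ meets $\gamma$ simply, at exactly these three points. So exactly one of them lies on any given line component $\ell$ of $\gamma$. There are more than $3\rho^2$ triples, and each point is in at most $2\rho+1$ of them. Hence $\ell$ contains more than three points of $P$, so it is not the line of a triple. It follows that all the points of the patch are smooth points of $\gamma$.

Suppose that three sequences in an abelian group have a constant sum over all $i+j+k=0$. Comparing neighboring triples shows that they are arithmetic progressions with a common difference. Applied to the indicator functions of $\ell$, this shows that $\ell$ contains one run and misses the other two. This gives the four types, and uniqueness follows from Bézout's theorem. Applied to the group parameters, it gives the progressions.

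Finally, suppose that the run $(b_j)$ lies on a line. Projection from $a_0$ maps this line homeomorphically onto the dual line of $a_0$, and maps the run to consecutive vertices. So no point of $P$ lies between two neighbors in the run. On a conic, argue in the same way, projecting from two points of the other run on the conic. $\square$

**Labels.** We give each good vertex the type of its cubic, and attach *labels* to the non-additive ones. Each label has a set of *members* in $P$.

- A vertex with an irreducible cubic $\gamma$ has the single label $\gamma$. Its members are the points of $P\cap\gamma$.
- A vertex with a conic $Q$ and a line $\ell$ has the single label $(Q,\ell)$, carried by $Q$.
- A multiplicative vertex has three labels, one for each side of its triangle. The label is the unordered pair of corners on that side, and is carried by the side.

In the last two cases, the members are the points that occur, with an index of absolute value at most $\rho-2$, in a run on the carrying curve in some patch with this label.

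Two labels carried by the same curve have no common member. Indeed, by Proposition 6, a member $p_0$ determines five consecutive terms $p_{-2},\ldots,p_2$ of its run. On a conic, $\ell$ is then the line through $p_{-1}p_2\cap p_0p_1$ and $p_{-2}p_1\cap p_{-1}p_0$. On a side, the corners are the fixed points of the projective map that shifts these terms. By Bézout's theorem, it follows that any two labels share at most nine members.

Call a label *large* if it has at least $n^{0.9}$ members. The next theorem needs no assumption on $t_2$.

**Theorem 7** *If $\rho$ exceeds a suitable absolute constant, then all but $O(n^2\rho^{-1/20})$ of the non-additive good vertices have only large labels.*

**Proof.** Take a hierarchical cutting of $L$ in a generic affine chart. Put $N_i=n/r^i$, and choose $q$ with $\rho/(4r)<N_q\le\rho/4$. A side of a cell of $\Xi_q$ contains $O(N_q)$ vertices, so we may discard the $O(n^2/N_q)$ vertices on the boundaries of these cells.

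For a remaining non-additive good vertex $v$ and $i\le q$, count, for each label of $v$, the members that meet the interior of the cell of $\Xi_i$ containing $v$. Let $m_i(v)$ be the smallest of these counts. Then $m_{i-1}(v)\ge m_i(v)$. We show that, for most $v$,
$$m_i(v)\ge N_i^{0.9}\qquad\text{for all }i\le q.\tag{2}$$
The case $i=0$ is the theorem.

**The finest level.** A segment from $v$ inside its cell of $\Xi_q$ crosses at most $\rho/4$ lines, so the cell lies well inside the patch of $v$. If (2) fails for $i=q$, then some run has fewer than $N_q^{0.9}$ lines meeting the cell, and the cell contains at most $N_q^{1.9}$ vertices. This accounts for $O(n^2N_q^{-0.1})$ vertices.

**The other levels.** Fix $i<q$ and a cell of $\Xi_i$, and write $N=N_i$. Consider the vertices $v$ in this cell for which (2) holds at level $i+1$ but fails at level $i$. They satisfy
$$N^{2/3}\le(N/r)^{0.9}\le m_i(v)<N^{0.9}.$$
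For each label $\sigma$ of such a vertex, let $m_\sigma$ be the number of its members meeting the cell. By Proposition 1, $\sum m_\sigma\le2N$.

A vertex of one of the first two types lies on two members of its label. So there are at most $\sum m_\sigma^2\le2N^{1.9}$ such vertices, where the sum is over the labels with $m_\sigma<N^{0.9}$.

For the multiplicative vertices, regard the labels as edges of a graph on the corners. Let $W$ be its adjacency matrix, with weights $\sqrt{m_\sigma}$. A triangle whose labels have counts $m_1\le m_2\le m_3$, with $m_1<N^{0.9}$, accounts for at most $m_1m_2\le N^{0.45}\sqrt{m_1m_2m_3}$ vertices. The total is therefore at most
$$N^{0.45}\operatorname{tr}W^3\le N^{0.45}(\operatorname{tr}W^2)^{3/2}=O(N^{1.95}).$$

There are $O(n^2/N_i^2)$ cells, so level $i$ accounts for $O(n^2N_i^{-1/20})$ vertices. These bounds form a geometric series, whose sum is $O(n^2\rho^{-1/20})$. $\square$

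## 4 Ordinary lines and cubic curves

We can now state the main result.

**Theorem 8** *Let $P$ be a set of $n$ points in the real projective plane that spans at most $Kn$ ordinary lines, where $K\ge1$. Then there is a standard set $S$ with $|P\,\triangle\,S|=O(K)$. The constant of proportionality is absolute.*

The proof requires the following counterpart of Theorem 7 for the additive type.

**Theorem 9** *For every $\varepsilon>0$ and every $\rho$ that is sufficiently large in terms of $\varepsilon$, the number of additive good vertices is at most $\varepsilon n^2+O_{\varepsilon,\rho}(t_2)$.*

**Discussion.** (a) A standard set spans linearly many ordinary lines, and adding or deleting one point changes their number by $O(n)$. So Theorem 8 has a converse. If $d$ is the least number of points in which $P$ differs from a standard set, then $t_2+n=\Theta((d+1)n)$.

(b) The count in Theorem 7 gains nothing for three concurrent lines, because two of the lines then do not determine the third. Theorem 9 shows instead that most additive patches cause a proportional number of vertices that are not good.

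**Proof of Theorem 8.** We assume Theorem 9, which is proved in Section 4.1. We may assume that $P$ is not collinear, and that $K\le\delta n$ for as small an absolute constant $\delta$ as we wish, since otherwise the assertion is trivial. In particular, $n\ge1/\delta$ is large. We fix a small absolute constant $\varepsilon$, then a large $\rho$, and then $\delta$.

**Finding the curve.** Call a vertex *large* if it is good and non-additive and all its labels are large. By Proposition 5 and Theorems 7 and 9, only $O(\varepsilon n^2)$ vertices are not large.

Let $\mathcal C$ consist of the curves carrying large labels, the line $\ell$ of each large label $(Q,\ell)$, and the lines with at least $n^{0.9}$ points of $P$. By Proposition 1, there are $O(n^{0.1})$ large labels, and $|\mathcal C|=O(n^{0.1})$. Obtain $P'$ from $P$ by removing the $O(n^{0.2})$ points that lie on two curves of $\mathcal C$.

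Call a pair of points of $P'$ *covered* if it lies on a line of $\mathcal C$ or belongs to the triple of a large vertex. By (1), the lines with between 4 and $k_0$ points contain $O(k_0t_2)$ pairs. By the Szemerédi–Trotter theorem, those with between $k_0$ and $n^{0.9}$ points contain $O(n^2/k_0+n^{1.9})$ pairs. Taking $k_0=1/\varepsilon$, we see that only $O(\varepsilon n^2)$ pairs are not covered.

Thus all but $O(\sqrt\varepsilon\,n)$ points are *typical*, meaning that they lie in $P'$ and belong to at most $\sqrt\varepsilon\,n$ uncovered pairs. Each typical point lies on exactly one curve of $\mathcal C$.

If a typical point $p$ lies on an irreducible cubic of $\mathcal C$, then so do all its partners in covered pairs. If $p$ lies on a conic $Q$ of $\mathcal C$, then these partners lie on $Q\cup\ell$, where $(Q,\ell)$ is the unique label on $Q$ having $p$ as a member.

Otherwise all typical points lie on lines of $\mathcal C$. Let $X$ be the number of pairs in $P'$ whose points lie on different lines of $\mathcal C$. Such a pair can be covered only by a multiplicative vertex. Apply Proposition 3, for each triangle of large labels, to the members in $P'$. A point of $P'$ is a member of at most one large label, and two labels belong to at most one triangle. Hence at most $\frac34X+O(n^{1.2})$ of these pairs are covered, where the error includes the triples with a point outside $P'$. So $X=O(\varepsilon n^2)$, and one line contains all but $O(\sqrt\varepsilon\,n)$ points.

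In all cases we have found a curve $\gamma$, which is a line, an irreducible cubic, or a conic together with a line, such that only $s=O(\sqrt\varepsilon\,n)$ points of $P$ are not smooth points of $\gamma$. Call these points *exceptional*.

**The case of a line.** Each exceptional point spans at least $n-2s$ ordinary lines with points of $\gamma$. So $s=O(K)$, and we are done.

**Balancing a conic and a line.** Let $\gamma=Q\cup\ell$, and let $A\subset Q$ and $B\subset\ell$ be the sets of non-exceptional points. Let $T$ be the number of collinear triples with two points in $A$ and one in $B$. A pair within $A$, or in $A\times B$, lies in such a triple unless its line is ordinary or contains an exceptional point. Hence both $|A|^2$ and $|A||B|$ equal $2T+O((K+s)n)$.

If $|A|\le n/3$, this gives $|A|=O(K+s)$, and we are back in the case of a line. We may therefore assume that
$$|A|=|B|+O(K+s).\tag{3}$$

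**Counting the exceptional points.** In this step we use $20$-good vertices. Let $S_0$ be $B$ if $\gamma=Q\cup\ell$, and the set of all non-exceptional points if $\gamma$ is irreducible. Then $|S_0|\ge n/4$.

Take $q\in P\setminus\gamma$. The dual line of $q$ meets the lines of $S_0$ in at least $n/12$ vertices. At most $41s\le n/24$ of these are within 20 steps, along $q$, of a vertex lying on another exceptional line. Suppose that one of the others is $20$-good. Then the two runs of its patch that cross $q$ lie on $\gamma$, so by Bézout's theorem each lies on a component of $\gamma$. In the reducible case one of them lies on $\ell$, so the other lies on $Q$. In both cases the cubic of the patch is $\gamma$, contradicting $q\notin\gamma$.

So the dual line of $q$ has at least $n/24$ vertices that are not $20$-good. By Proposition 5, there are $O(K)$ such points $q$. Since $\gamma$ has at most two singular points, $s=O(K)$.

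**Finding the coset.** Suppose that $\gamma$ is irreducible, and let $A$ be the set of non-exceptional points. If $a,a'\in A$ are distinct and $-a-a'\notin A$, then their line is ordinary or contains an exceptional point. There are $O(Kn)$ such pairs. Proposition 4, applied to $A,A,-A$, shows that $A$ differs in $O(K)$ points from a coset $g+H$, and that $-g+H=2g+H$. This is a standard set of type (c).

If $\gamma=Q\cup\ell$, then (3) allows us to apply Proposition 4 in the same way to $A,A,-B$. Thus $A$ and $B$ differ in $O(K)$ points from $g+H$ and $-2g+H$. Since $H$ is finite and large, the group is $\mathbb R/\mathbb Z$. These two cosets form a standard set of type (b). $\square$

### 4.1 A proof of Theorem 9

We work in the dual plane. Fix a small absolute constant $\kappa$ and a much smaller absolute constant $\xi$. Then choose $M$ large in terms of $\varepsilon$, and $\rho$ large in terms of $M$.

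**Lattices and ladders.** Let $v$ be an additive good vertex, and send the line dual to the common point of its cubic to infinity. By Proposition 6, the runs become families of equally spaced parallel lines. They extend to an infinite triangular grid, which we call the *lattice* of $v$. We use the Euclidean metric in which this grid is equilateral and neighboring parallel lines are at distance 1.

Each of the three infinite families is a *ladder*, and the common point at infinity of its lines is its *apex*. A ladder determines the line at infinity. Two ladders belong to at most two common lattices, since the third ladder must follow one of the two diagonals.

A line of $L$ that is not a grid line is *foreign*, and a grid line that is not in $L$ is *missing*. Let $w=w(v)$ be the least positive integer such that more than $\xi w$ foreign or missing lines pass within distance $w+1$ of $v$.

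Inside the patch, the sides of the unit triangles are edges of the arrangement, because the complementary projective segments contain other vertices of the patch. So no foreign or missing line passes within $\rho-2$ of $v$, and $w\ge\rho/2$. Also $w\le n$, since $L$ has only $n$ lines.

Let $D$ and $D^+$ be the closed discs about $v$ of radii $w$ and $(1+\kappa)w$. At most $\xi w$ foreign or missing lines meet $D$, and so at most $7w$ lines of $L$ meet $D$. Call $v$ *light* if at most $Mw$ foreign lines meet $D^+$, and *heavy* otherwise.

Let $x$ be a line at distance at most $(1+50\kappa)w$ from $v$. Its *chord* is the segment of length $w/50$ centered at its point nearest to $v$. Its two *steep* ladders are the two that make the largest angles with it. Both angles are at least $30^\circ$. A line crossing the chord at angle $\theta$ passes within $((1+50\kappa)\cos\theta+0.01)w$ of $v$. Hence:

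$(*)$ *A line crossing the chord at angle $\theta$ meets $D$ if $\sin\theta\ge1/6$, and passes within $0.9w$ of $v$ if $\theta\ge30^\circ$.*

**Defects near a light vertex.** Let $v$ be light, so that at most $(M+7)w$ lines of $L$ meet $D^+$. We claim that $D^+$ contains at least $c_1w^2$ vertices of $E_0$, each lying on a line of $L$ that is a grid line within $0.9w$ of $v$. Here $c_1>0$ is absolute. Call the middle part of a chord, of length $\kappa w/2$, its *core*.

Suppose first that at least $\xi w/2$ foreign lines pass within $(1+\kappa/2)w$ of $v$. Let $x$ be one of them, with steep ladders $A$ and $B$. Its core lies in $D^+$ and contains at least $\kappa w/50$ disjoint half-open segments of length 20. Each segment is crossed by at least ten lines of each of $A$ and $B$. Discard the segments crossed by a foreign or missing line that meets $D$, and those crossed by more than $\rho$ lines of $L$. At most $\xi w+(M+7)w/\rho$ segments are discarded, so at least $\kappa w/100$ remain.

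No vertex on a remaining segment is good. Otherwise all the lines of $L$ crossing the segment would belong to two runs of one patch. By $(*)$, these include ten lines of $A$ and ten of $B$. A run with four concurrent lines consists of concurrent lines, by Bézout's theorem. So one run would be parallel to $A$ and the other to $B$. By $(*)$ again, the lines of these runs that cross the segment are grid lines. Thus $A$ and $B$ would cross the segment at the same points. Then $x$ is either a line of the third ladder or perpendicular to it. The first is impossible because $x$ is foreign, and the second because $A$ and $B$ are the steep ladders.

So each such $x$ contains at least $\kappa w/100$ vertices of the required kind. Take $\lceil\xi w/2\rceil$ of these lines. Any two share at most one vertex and $\xi\ll\kappa$, so the claim follows.

In the remaining case, at least $\xi w/2$ missing lines pass within $w+1$ of $v$. The core of each lies within $(1+\kappa/2)w$ of $v$ and contains at least $\kappa w/4$ lattice points. By $(*)$, at most $\xi w$ of these points lie on a second missing line, and by assumption at most $\xi w/2$ lie on a foreign line. The others are vertices of multiplicity 2, and they are distinct for distinct missing lines. This proves the claim.

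**Counting the light vertices.** Index the grid lines $a_i,b_j,c_k$ starting from $v$. By the claim and the pigeonhole principle, we may assume by symmetry that $c_2w$ lines $b_j\in L$, with $0\le j\le0.9w$, each contain $c_2w$ vertices of $E_0$ in $D^+$. Here $0<c_2\le1/4$ depends only on $M$. Put $\eta=c_2/(M+7)$.

For a set $E$ of vertices, consider the intervals of consecutive vertices, on lines of $L$, in which at least an $\eta$-fraction of the vertices belong to $E$. Let $E^*$ be the union of these intervals. The covering property gives $|E^*|\le2\|E\|/\eta$, and clearly $\|E^*\|\le3|E^*|+\|E_0\|$. Put $E_1=E_0^*$, $E_2=E_1^*$ and $E_3=E_2^*$. By Proposition 5, $|E_3|=O_{M,\rho}(t_2)$.

All the vertices in $D^+$ on our $c_2w$ lines belong to $E_1$. The lattice point $(i,j,k)$ is at squared distance $\frac23(i^2+j^2+k^2)$ from $v$. Hence $a_i$ meets $b_j$ inside $D$ whenever $-0.6w\le i\le-0.3w$ and $0\le j\le0.9w$. At least $w/4$ of these lines $a_i$ belong to $L$, and all their vertices in $D$ belong to $E_2$. They cross $b_0$ inside $D$, so $v\in E_3$. Thus there are $O_{M,\rho}(t_2)$ light vertices.

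**Lines grazing a heavy disc.** Discard every vertex with $Z(v,k)>k^{1.0005}$ for some power of two $k\ge\rho/2$. By Proposition 2, this discards $O(n^2\rho^{-0.0005})$ vertices.

Call a line of a ladder *firm* if it and its two neighbors in the ladder belong to $L$, and no other parallel line of $L$ lies between these neighbors. Three consecutive lines determine a ladder. So a line is firm in at most one ladder with a given apex. All but $3\xi w$ of the grid lines within $0.9w$ of $v$ are firm.

*Claim. For each remaining heavy vertex $v$, there are a ladder $B$ of its lattice, a number $\lambda$ with $\kappa M/8\le\lambda\le w^{0.01}$, and at least $\lambda w$ lines $x\in L$ with the following properties.*

1. *The line $x$ misses $D$, passes within $(1+50\kappa)w$ of $v$, and has $B$ as a steep ladder.*
2. *Some segment of the chord of $x$ is crossed by at most $\lambda^3w$ lines of $L$, of which at least $\lambda^{-1/2}w$ are firm lines of $B$.*

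To prove this, take a $\kappa w$-net of at most $7/\kappa$ points on $\partial D$. For some point $e$ of the net, at least $\kappa Mw/8$ lines of $L$ miss $D$ and pass within $2\kappa w$ of $e$. Regard the tangent at $e$ as horizontal, with $D$ below it. Let $B$ be a ladder making an angle of at least $60^\circ$ with the tangent.

Let $R$ be the parallelogram centered at $e$, with sides of length $40\kappa w$ that are horizontal or parallel to $B$. Its bottom side lies inside $D$. If a line $x$ meets $R$ and misses $D$, then it makes an angle $O(\sqrt\kappa)$ with the horizontal, and $x\cap R$ is within $O(\sqrt\kappa)w$ of the point of $x$ nearest to $v$. So $x$ has property 1, and $x\cap R$ is part of its chord.

Put $m=\lceil10\kappa w\rceil$. Let $g_{-m},\ldots,g_m$ be the intersections with $R$ of successive firm lines of $B$, with $g_0$ nearest to $e$. For $t\ge0$, let $R_t$ be the part of $R$ between $g_{-m_t}$ and $g_{m_t}$, where $m_t=\lfloor(1-2^{-t-1})m\rfloor$. Let $n_t$ be the number of lines of $L$ that meet $R_t$ and miss $D$. Then $n_0\ge\kappa Mw/8$.

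Follow one of these $n_t$ lines in a direction in which it does not ascend. It cannot leave $R$ through the top or the bottom. So it crosses all the segments $g_j$ with $m_t\le j\le m_{t+1}$, or all those with $-m_{t+1}\le j\le-m_t$. Either group has at least $m2^{-t-2}$ segments.

As in Borel's lemma on the growth of monotone functions, take the first $t$ for which $n_t\ge w^{1.01}$ or $n_{t+1}\le n_t^2/w$. Up to this point, the ratio $n_t/w$ is at least squared at each step. Hence $2^t\le\log_2(n_t/w)$ and $2^t\le\log_2w$.

If $n_t<w^{1.01}$, put $\lambda=n_t/w$. Inside $R_{t+1}$, each of the $n_t$ lines crosses at least $m/(4\log_2\lambda)\ge\lambda^{-1/2}w$ firm lines of $B$, and at most $\lambda^2w+7w\le\lambda^3w$ lines in all. This proves the claim in this case.

If $n_t\ge w^{1.01}$, then one of the two groups consists of $m'\ge w/\log^2w$ segments, each crossed by at least $d=\lfloor w^{1.01}/2\rfloor$ lines that miss $D$. On each of these segments, pick the $d$ lowest such lines, breaking ties arbitrarily. Let $k$ be the power of two in $[w^{1.01},2w^{1.01})$.

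Suppose that a line is picked at the point $p\in g_j$. Any line crossing the open segment $vp$ meets $D$ or crosses $g_j$ below $p$. So there are at most $7w+d\le k$ such lines. Hence at most $Z(v,k)\le w^{1.0106}$ distinct lines are picked.

There are $m'd$ picks, and the lines picked fewer than $w^{0.999}$ times account for less than half of them. No line is picked more than $m'$ times. So at least $d/2$ lines are picked at least $w^{0.999}$ times each. For such a line, let $p$ and $p'$ be the extreme points at which it is picked. A line crossing the open segment $pp'$ passes through $v$ or crosses one of the open segments $vp$, $vp'$. There are thus at most $2k+3$ such lines. The claim now holds with $\lambda=w^{0.01}/5$.

**Marking.** Say that $v$ has *class* $\mu$ if $\mu$ is the power of two with $\mu\le\lambda<2\mu$. Fix a class $\mu$ that occurs, and put $N=\mu^{15}$. Then $N\le n$.

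For each $x\in L$, list the other lines in the order in which they cross $x$, breaking ties arbitrarily. Cut the list into blocks of $N$ lines, with one block possibly shorter. For a ladder $B$, let $S(x,B)$ be the set of firm lines of $B$ whose block contains at least $N^{2/3}$ lines through the apex of $B$. Apply Proposition 1 in each block, and recall that a firm line and an apex determine the ladder. We obtain
$$\sum_{x,B}|S(x,B)|=O(n^2).\tag{4}$$

The segment in property 2 meets at most $\lambda^3w/N+3$ blocks. So at most $8w/\mu^2+3\mu^{10}\le\frac12\lambda^{-1/2}w$ of its firm lines of $B$ lie outside $S(x,B)$. Consequently, for each line $x$ of the claim,
$$\text{the chord of }x\text{ is crossed by }\Omega(\mu^{-1/2}w)\text{ lines of }S(x,B).\tag{5}$$

**Packing.** For each lattice, go through the remaining heavy vertices with that lattice in order of decreasing $w$. *Select* a vertex if the disc of radius $2w$ about it is disjoint from the corresponding discs of those already selected. Every vertex considered is within $4w(v)$ of a selected vertex $v$ with the same lattice. It therefore suffices to bound $\sum w(v)^2$ over the selected vertices.

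Fix a line $x$ and a ladder $B$. Consider the selected vertices of class $\mu$, over all lattices, for which $B$ is the ladder of the claim and $x$ is one of its lines. These lattices have the same line at infinity. Choose affine coordinates in which $x$ is the horizontal axis and $B$ consists of the vertical lines with integer abscissas. Each of the vertices gives a chord $I$ on $x$, of length $|I|=\Theta(w)$ in these coordinates.

Let $I^\circ$ be the set of points $q$ such that $[q-3,q+3]$ is contained in $I$ and meets no foreign or missing line that meets $D$. There are at most $\xi w$ such lines, so $|I^\circ|\ge|I|/2$.

We show that no point $q$ belongs to more than two of the sets $I^\circ$. Among the vertices whose sets contain $q$, choose $v$ so that its other steep ladder $A$ has the largest absolute slope. Let $v'$ be any of these vertices, with disc $D'$ and other steep ladder $A'$.

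In the metric of $v'$, the directions of $x$, $B$ and $A'$ make pairwise angles of at least $30^\circ$. So the direction of $A'$ is $e_1+e_2$, where $e_1$ is along $x$, $e_2$ is along $B$, and $|e_2|\ge|e_1|/2$ by the law of sines. The direction of $A$ is $e_1+se_2$ with $|s|\ge1$. Its angle $\theta$ with $x$ therefore satisfies
$$\sin\theta\ge\frac{|e_2|/2}{|e_1|+|e_2|}\ge\frac16.$$

By $(*)$, every line parallel to $A$ that crosses $J=[q-3,q+3]$ meets both $D$ and $D'$. By the definition of $I^\circ$, such a line belongs to $L$ exactly when it is a grid line for $v$, and also exactly when it is a grid line for $v'$. The lines of $A$ cross $x$ with spacing at most 2, so at least three of them cross $J$. Hence $A$ is also a ladder of the lattice of $v'$.

Only two lattices contain both $A$ and $B$. Each contributes at most one selected vertex, because a chord lies within $2w$ of its vertex. So $q$ belongs to at most two of the sets $I^\circ$, as asserted.

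It follows that $\sum|I|\le4\left|\bigcup I\right|$. By (5) and the covering property, $\left|\bigcup I\right|=O(\mu^{1/2}|S(x,B)|)$. Now sum over $x$ and $B$. Each selected vertex of class $\mu$ is counted for at least $\mu w$ lines $x$, so (4) gives
$$\sum_{v\text{ selected, of class }\mu}\mu\,w(v)^2=O(\mu^{1/2}n^2).$$
Dividing by $\mu$ and summing over the powers of two $\mu\ge\kappa M/16$, we conclude that the number of heavy vertices, including the discarded ones, is
$$O\left(n^2M^{-1/2}+n^2\rho^{-0.0005}\right).$$
This is at most $\varepsilon n^2$, by the choice of $M$ and $\rho$. Together with the bound on the light vertices, this proves Theorem 9, and with it Theorem 8. $\square$

## 5 Further implications

We first return to triple points. The following is a stability version of the orchard theorem of [7], valid in the entire range.

**Corollary 10** *If $n$ lines in the real projective plane have at least $n^2/6-Kn$ triple points, where $K\ge1$, then their dual points differ in $O(K)$ points from a standard set of type (c).*

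**Proof.** We may assume that $K/n$ is small. Each triple point uses at least three pairs of lines, so $t_2\le3Kn$, and Theorem 8 applies. A set of $n$ points that differs in $O(K)$ points from a set of type (a) or (b) spans at most $n^2/8+O(Kn)$ lines with three or more points. This is too few. $\square$

Jamison [9] proved that $n$ points, no three collinear, that determine only $n$ directions form an affinely regular polygon. Pilatte [12] treated $n+1$ directions for large $n$, using the theorem of Green and Tao. Elekes [4] conjectured that $Cn$ directions force six of the points onto a conic. Theorem 8 gives much more when $C$ is close to 1.

**Corollary 11** *Let $P$ be a set of $n$ points in $\mathbb R^2$, no three collinear, that determines at most $n+K$ directions, where $K\ge1$. Then $P$ differs in $O(K)$ points from the vertex set of an affinely regular polygon.*

**Proof.** Again we may assume that $K/n$ is small. Add to $P$ the set $U$ of its directions, as points at infinity. Then $n-1\le|U|\le n+K$, and the union spans $n|U|-n(n-1)\le(K+1)n$ ordinary lines.

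The standard set given by Theorem 8 has $n-O(K)$ points on the line at infinity and $n-O(K)$ points off it. So it is of type (b), and its distinguished line is the line at infinity. The projective map in (b) is therefore affine. $\square$

**Remarks.**

(1) The proof gives a very large constant in Theorem 8, and we have not tried to optimize it.

(2) Theorem 7 holds for every arrangement. The assumption that there are few ordinary lines is what supplies the patches, through (1). For sets that span only $cn^2$ lines with three or more points, with $c$ small, we have no substitute for (1).
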